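\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Lip}{\mathop{\mathbf{Lip}}\nolimits}
\newcommand{\sgn}{\mathop{\mathrm{sgn}}\nolimits}

\title{The sharp Markov type constant of\\
Alexandrov spaces of nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Alexandrov space of nonnegative curvature has Markov type $2$
with constant $1$. This answers a question of Ohta and Pichot and of Andoni, Naor
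and Neiman. As a corollary, nonnegative curvature of a geodesic metric space is
equivalent to Markov type $2$ with constant $1$.
\end{abstract}

\section{Introduction}\label{sc:int}

The purpose of this article is to determine how fast a stationary, reversible
Markov chain can move in a nonnegatively curved metric space. We show that it
obeys exactly the same bound as in a Hilbert space.

A metric space has Markov type $2$ with constant $K$ if the mean square
displacement of any such chain after $l$ steps is at most $K^2l$ times that after
one step. Ball \cite{B} introduced this property in his work on the extension of
Lipschitz maps, and he showed that Hilbert spaces have it with $K=1$. Naor, Peres,
Schramm and Sheffield \cite{NPSS} established Markov type $2$ for $2$-uniformly
smooth Banach spaces, trees and hyperbolic groups. Ohta \cite{O1} then proved it
for all Alexandrov spaces of nonnegative curvature, with $K=1+\sqrt{2}$. The best
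constant previously known for this class is
\[ K=\sqrt{1+\sqrt{2}+\sqrt{4\sqrt{2}-1}}=2.08\ldots, \]
due to Andoni, Naor and Neiman \cite[Corollary 26]{ANN}.

The value of the constant has a geometric meaning. Ohta and Pichot \cite{OP}
showed that a geodesic space with $K=1$ must be nonnegatively curved. The converse
was left open in \cite{OP} and \cite{ANN}, and is recorded as
\cite[Question 1.1]{Z1}. Zolotov verified it for compact flat manifolds and
$2$-Wasserstein spaces over Euclidean spaces \cite{Z1}, and for spheres and other
quotients of compact Lie groups with bi-invariant metrics \cite{Z2}.

Our main theorem (Theorem \ref{th:main}) gives $K=1$ for every Alexandrov space of
nonnegative curvature, with no assumption on dimension, compactness or
completeness. We obtain a characterization of nonnegative curvature by Markov
chains (Corollary \ref{cr:char}) and a better constant in Ohta's extension theorem
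(Corollary \ref{cr:Lip}).

The proofs in \cite{O1} and \cite{ANN} use the Lang--Schroeder--Sturm inequality
to double the time, and the triangle inequality to reach the times which are not
powers of $2$. We use barycenters instead. Replacing both ends of a path by
barycenters shortens it by two steps at no loss, and this settles all even times.
For odd times we take barycenters of the lazy chain, for which the first order
errors at the two ends of a path cancel. The second order error is controlled by a
comparison inequality along a geodesic (Proposition \ref{pr:key}), which is our
main tool. The time $l=3$ needs one further argument.

Section \ref{sc:Mark} fixes the terminology on Markov type. Section \ref{sc:Alex}
treats Alexandrov spaces and their barycenters, and Section \ref{sc:comp} contains
the comparison inequality. We prove the main theorem in Section \ref{sc:thm}, and
comment on the equality case and on tree comparison in Section \ref{sc:rem}.

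\section{Markov type}\label{sc:Mark}

A stationary, reversible Markov chain on $\{1,\ldots,N\}$ is given by a
probability vector $(\pi_i)$ and a matrix $A=(a_{ij})$ with
\begin{equation}\label{eq:A}
a_{ij}\ge 0,\qquad \sum_{j=1}^N a_{ij}=1,\qquad \pi_ia_{ij}=\pi_ja_{ji}.
\end{equation}
The powers $A^l=(a_{ij}^{(l)})$ also satisfy \eqref{eq:A}. States with $\pi_i=0$
play no role, so we assume that all $\pi_i$ are positive. For points
$x_1,\ldots,x_N$ of a metric space $(X,d)$, put
\[ \cE(l):=\sum_{i,j=1}^N \pi_i a_{ij}^{(l)} d(x_i,x_j)^2 . \]
Two normalizations of the Markov type constant are in use.

\begin{definition}(Markov type, \cite{B})
Let $M_2^*(X)$ be the infimum of $K\ge1$ such that
\begin{equation}\label{eq:M*}
\cE(l)\le K^2 l\,\cE(1)\qquad\text{for all } l\in\N
\end{equation}
holds for all chains and all points as above. Let $M_2(X)$ be the infimum of
$K\ge1$ for the same statement with \eqref{eq:M*} replaced by
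\begin{equation}\label{eq:M}
(1-\alpha)^2\sum_{l=1}^\infty \alpha^l\cE(l)\le K^2\alpha\,\cE(1)
\qquad\text{for all }\alpha\in(0,1).
\end{equation}
We say that $X$ has \emph{Markov type $2$} if $M_2(X)<\infty$.
\end{definition}

Summing the series shows that $M_2(X)\le M_2^*(X)$, and the two constants are
finite simultaneously (\cite[Theorem 1.6]{B}). The constant $M_2$ is Ball's
original one, and is the one so denoted in \cite{O1}. The question of \cite{ANN}
and \cite{Z1} concerns the larger constant $M_2^*$.

For a Banach space $Y$, let $C_2(Y)$ be the least $C\ge1$ such that
\[ \Big\|\frac{v+w}{2}\Big\|^2\le\frac12\|v\|^2+\frac12\|w\|^2
   -\frac{1}{4C^2}\|v-w\|^2\qquad\text{for all }v,w\in Y. \]
The space $Y$ is \emph{$2$-uniformly convex} if $C_2(Y)<\infty$. We quote Ball's
extension theorem in the form given in \cite{O1}.

\begin{theorem}[{\cite[Theorems 1.7, 4.1]{B}}]\label{th:Ball}
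Suppose that $X$ has Markov type $2$ and that $Y$ is $2$-uniformly convex. Then
each Lipschitz map $h$ from a subset of $X$ to $Y$ has an extension
$\tilde h:X\to Y$ with $\Lip(\tilde h)\le 6M_2(X)C_2(Y)\Lip(h)$.
\end{theorem}

\section{Alexandrov spaces and barycenters}\label{sc:Alex}

By a \emph{geodesic} we always mean a minimal one of constant speed, parametrized
by $[0,1]$ unless stated otherwise. Its length, which may be zero, is denoted by
$|\gamma|$. A metric space is \emph{geodesic} if any two of its points are joined
by a geodesic. See \cite{BBI} for background.

\begin{definition}
A geodesic metric space $(X,d)$ is an \emph{Alexandrov space of nonnegative
curvature} if, for every point $x$ and every geodesic $\gamma$, the function
\begin{equation}\label{eq:conc}
s\longmapsto d\big(x,\gamma(s)\big)^2-s^2|\gamma|^2
\end{equation}
is concave on $[0,1]$.
\end{definition}

By continuity, this is equivalent to the midpoint condition used in \cite{O1}.
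For $p,x,y\in X$, we write
\[ [x,y]_p:=\frac12\big\{d(p,x)^2+d(p,y)^2-d(x,y)^2\big\}. \]

\begin{theorem}[{\cite[Theorem 1.4]{S}, see also \cite{LS}}]\label{th:S}
A geodesic metric space $X$ has nonnegative curvature if and only if
$\sum_{i,j=1}^n a_ia_j[x_i,x_j]_p\ge0$ for all $n\in\N$, all
$p,x_1,\ldots,x_n\in X$ and all $a_1,\ldots,a_n\ge0$.
\end{theorem}

Let $X$ be an Alexandrov space of nonnegative curvature with more than one point,
and let $\xi,\zeta$ be geodesics issuing from $p$. By \eqref{eq:conc},
\begin{equation}\label{eq:mono}
s\longmapsto [\xi(s),y]_p/s \quad\text{is nondecreasing, for every }y\in X.
\end{equation}
Hence $[\xi(s),\zeta(t)]_p/(st)$, which is at least $-|\xi||\zeta|$, has a limit
$\langle\xi,\zeta\rangle$ as $s,t\downarrow0$. We have
$\langle\xi,\xi\rangle=|\xi|^2$ and the hinge comparison
\begin{equation}\label{eq:hinge}
d\big(\xi(s),\zeta(t)\big)^2\le s^2|\xi|^2+t^2|\zeta|^2-2st\langle\xi,\zeta\rangle .
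\end{equation}
For geodesics $\xi_i$ issuing from $p$, Theorem \ref{th:S} gives in the limit
\begin{equation}\label{eq:copos}
\sum_{i,j}a_ia_j\langle\xi_i,\xi_j\rangle\ge0\qquad\text{whenever all }a_i\ge0.
\end{equation}

We shall need minimizers, so we enlarge the space. The metric ultrapower
$X^\omega$, along a nonprincipal ultrafilter on $\N$, is geodesic and contains $X$
isometrically. It has nonnegative curvature by Theorem \ref{th:S}. It also has the
following property.
\begin{itemize}
\item[(M)] Let $y_1,\ldots,y_k$ be points of the space, and let $H\ge0$ be a
continuous function of $(t_{ij})\in[0,\infty)^{n\times k}$ which tends to infinity
with $\max_i\min_j t_{ij}$. Then
$(z_1,\ldots,z_n)\mapsto H\big((d(z_i,y_j))_{i,j}\big)$ attains its infimum.
\end{itemize}
Indeed, represent $y_j$ by a bounded sequence $(y_j^m)_m$ in $X$, and choose
$(z_1^m,\ldots,z_n^m)$ within $1/m$ of the infimum for the data $y_j^m$. The
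sequences $(z_i^m)_m$ are bounded and represent a minimizer. Since Markov type
passes to subsets, \emph{we assume {\rm (M)} from now on}.

A \emph{measure} will be a nonzero finite sum $\mu=\sum_ia_i\delta_{x_i}$ with
$a_i\ge0$; the points $x_i$ need not be distinct. Its mass is $|\mu|$. We put
\begin{gather*}
F_\mu(x):=\int d(x,y)^2\,d\mu(y),\qquad V(\mu):=\min_X F_\mu,\\
I(\mu,\nu):=\int F_\mu\,d\nu,\qquad
[\mu,\nu]_p:=\iint[x,y]_p\,d\mu(x)\,d\nu(y).
\end{gather*}
Any minimizer of $F_\mu$ is called a \emph{barycenter} of $\mu$. The next lemma is
known; see \cite{Y}, \cite{O2}, \cite{LPRS} and \cite{P}. We include its short
proof.

\begin{lemma}\label{lm:bar}
Let $b$ be a barycenter of $\mu=\sum_ia_i\delta_{x_i}$, and let $\xi_i$ be any
geodesic from $b$ to $x_i$. Then $\sum_ia_i\langle\xi_i,\zeta\rangle=0$ for every
geodesic $\zeta$ issuing from $b$, and
\begin{equation}\label{eq:Jen}
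F_\mu(y)\le V(\mu)+|\mu|\,d(b,y)^2\qquad\text{for all }y\in X.
\end{equation}
\end{lemma}

\begin{proof}
Put $T(\zeta):=\sum_ia_i\langle\xi_i,\zeta\rangle$. By \eqref{eq:hinge},
\[ 0\le F_\mu\big(\zeta(t)\big)-F_\mu(b)\le|\mu|t^2|\zeta|^2-2tT(\zeta). \]
Thus $T(\zeta)\le0$ for every $\zeta$, and in particular
$\sum_{i,j}a_ia_j\langle\xi_i,\xi_j\rangle\le0$. Adding $\zeta$ with weight $\ve$
in \eqref{eq:copos}, we get $2\ve T(\zeta)+\ve^2|\zeta|^2\ge0$ for all $\ve>0$.
Hence $T(\zeta)=0$, and the case $t=1$ above is \eqref{eq:Jen}.
\end{proof}

We measure the failure of $p$ to be a barycenter in a global and in a local way:
\begin{align*}
r_\mu(p)&:=\sqrt{|\mu|\{F_\mu(p)-V(\mu)\}},\\
S_\mu(p)&:=\limsup_{y\to p}\frac{\{F_\mu(p)-F_\mu(y)\}_+}{2d(p,y)}
=\limsup_{y\to p}\frac{([\mu,\delta_y]_p)_+}{d(p,y)} .
\end{align*}
Note that $S_\mu(p)$ does not change when a multiple of $\delta_p$ is added to
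$\mu$.

\begin{lemma}\label{lm:Lip}
The function $r_\mu$ is $|\mu|$-Lipschitz. Consequently, $F_\mu$ is
$2(r_\mu(p)+|\mu|\ve)$-Lipschitz on the ball of radius $\ve$ about $p$, and
$S_\mu(p)\le r_\mu(p)$.
\end{lemma}

\begin{proof}
We may assume $|\mu|=1$. Fix $x,y\in X$. The function $M(t):=V(\mu+t\delta_y)$ is
concave and Lipschitz on $[0,\infty)$. Where it is differentiable, we have
$M'(t)=d(b_t,y)^2$ for any barycenter $b_t$ of $\mu+t\delta_y$. So \eqref{eq:Jen}
says that $F_\mu(y)\le\{(1+t)M(t)\}'$ almost everywhere. Integration gives
\[ tF_\mu(y)+V(\mu)\le(1+t)M(t)\le(1+t)\{F_\mu(x)+td(x,y)^2\}. \]
This means $r_\mu(y)^2\le(1+t^{-1})r_\mu(x)^2+(1+t)d(x,y)^2$, and it remains to
minimize over $t>0$. The other assertions follow from
$F_\mu=V(\mu)+r_\mu^2/|\mu|$.
\end{proof}

\begin{lemma}\label{lm:CS}
For any measures $\mu,\nu$ and any $p\in X$, we have
$[\mu,\nu]_p\ge-S_\mu(p)S_\nu(p)$.
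\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{eq:rr}
[\mu,\nu]_p\ge-r_\mu(p)r_\nu(p).
\end{equation}
By homogeneity, let $|\mu|=|\nu|=1$. Let $b$ be a barycenter of $\delta_p+\ve\nu$
and put $\rho:=d(p,b)$. Then $r_\nu(b)\le r_\nu(p)$. If $\rho>0$, compare $b$ with
the point at distance $h$ from it on a geodesic to $p$. Lemma \ref{lm:Lip} gives
\[ \rho^2+\ve r_\nu(b)^2\le(\rho-h)^2+\ve(r_\nu(b)+h)^2 , \]
and letting $h\downarrow0$ shows $\rho\le\ve r_\nu(p)$. Now integrate
\eqref{eq:Jen} for $\delta_p+\ve\nu$ against $\mu$. This yields
\begin{align*}
F_\mu(p)+\ve I(\mu,\nu)&\le\ve F_\nu(p)+(1+\ve)F_\mu(b)\\
&\le\ve F_\nu(p)+(1+\ve)\{F_\mu(p)+2r_\mu(p)\rho+\rho^2\}.
\end{align*}
The terms of first order in $\ve$ give
$I(\mu,\nu)\le F_\mu(p)+F_\nu(p)+2r_\mu(p)r_\nu(p)$, which is \eqref{eq:rr}.

Next, adding $\Lambda\delta_p$ to $\mu$ and to $\nu$ leaves $[\mu,\nu]_p$
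unchanged. A barycenter $b$ of $\mu+\Lambda\delta_p$ satisfies
$\Lambda d(p,b)^2\le F_\mu(p)$, so it tends to $p$ as $\Lambda\to\infty$. Therefore
\begin{align*}
r_{\mu+\Lambda\delta_p}(p)^2
&\le(|\mu|+\Lambda)\big\{2\big(S_\mu(p)+o(1)\big)d(p,b)-\Lambda d(p,b)^2\big\}\\
&\le S_\mu(p)^2+o(1).
\end{align*}
The same holds for $\nu$, and the lemma follows from \eqref{eq:rr}.
\end{proof}

\section{A comparison along geodesics}\label{sc:comp}

Let $\mu,\nu$ be probability measures, and let $\gamma$ be a geodesic of length $L$
from $p$ to $q$. We think of $p$ and $q$ as approximate barycenters of $\mu$ and
$\nu$, and we want to estimate
\[ Z:=I(\mu,\nu)-F_\mu(p)-F_\nu(q)-L^2 \]
from above. The quality of the approximation is expressed by
\[ \theta_\lambda(\mu,p):=F_\mu(p)-V(\mu+\lambda\delta_p)\ge0\qquad(\lambda\ge0). \]
Define
\begin{align*}
f(s)&:=F_\mu\big(\gamma(s)\big)-F_\mu(p)-s^2L^2=-2[\mu,\delta_{\gamma(s)}]_p,\\
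g(t)&:=F_\nu\big(\gamma(1-t)\big)-F_\nu(q)-t^2L^2=-2[\nu,\delta_{\gamma(1-t)}]_q .
\end{align*}
These are concave Lipschitz functions on $[0,1]$ which vanish at $0$. If
$\mu=\sum_ka_k\delta_{y_k}$ and $\xi_k$ is a geodesic from $p$ to $y_k$, then
\eqref{eq:hinge} bounds the right derivative of $f$ at $0$:
\begin{equation}\label{eq:f'}
f'(0)\le-2\sum_ka_k\langle\xi_k,\gamma\rangle .
\end{equation}
The analogous bound holds for $g'(0)$, with $\gamma$ reversed.

\begin{lemma}\label{lm:pt}
Let $s\in(0,1)$ and $t=1-s$ be such that $f'(s)$ and $g'(t)$ exist. Let
$\lambda_1,\lambda_2\ge0$ and $P,Q>0$ satisfy $(1+\lambda_1)(1+\lambda_2)\le PQ$.
Then, with $f,f'$ evaluated at $s$ and $g,g'$ at $t$,
\begin{align*}
Z\le{}& f+tf'+g+sg'\\
&+P\{\theta_{\lambda_1}(\mu,p)+f-sf'\}+Q\{\theta_{\lambda_2}(\nu,q)+g-tg'\}.
\end{align*}
\end{lemma}

\begin{proof}
Put
\[ U_1:=(1+\lambda_1)\{\theta_{\lambda_1}(\mu,p)+f-sf'\},\qquad
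   U_2:=(1+\lambda_2)\{\theta_{\lambda_2}(\nu,q)+g-tg'\}. \]
Both numbers are nonnegative by concavity, so it is enough to prove
\begin{equation}\label{eq:pt}
Z\le f+tf'+g+sg'+2\sqrt{U_1U_2}.
\end{equation}
If $L=0$, then $f=g=0$, $U_1=r_{\mu+\lambda_1\delta_p}(p)^2$ and
$U_2=r_{\nu+\lambda_2\delta_p}(p)^2$, so \eqref{eq:pt} follows from \eqref{eq:rr}.

Suppose $L>0$. Set $m:=\gamma(s)$ and $c(u):=\gamma(s+u/L)$ for $u\in[-sL,tL]$. The
derivatives of $F_\mu\circ c$ and $F_\nu\circ c$ at $0$ are
\[ \alpha:=f'/L+2sL,\qquad \beta:=-g'/L-2tL . \]
We shall cancel these derivatives by adding masses on $c$, and then apply Lemma
\ref{lm:CS} at $m$.

Let $x\in X$ and $\rho:=d(m,x)$. By \eqref{eq:conc}, there is $k=k(x)\in\R$ with
\begin{equation}\label{eq:k1}
d\big(x,c(u)\big)^2\le\rho^2-2ku+u^2\qquad\text{for all }u\in[-sL,tL],
\end{equation}
and $|k|\le\rho$ by the triangle inequality. For $u\ne0$, it follows that
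$d(x,c(u))\le|u|-k\sgn u+\rho^2/(2|u|)$. Apply this also to a fixed $u'$ of the
opposite sign, and use $d(x,c(u))\ge|u|+|u'|-d(x,c(u'))$. We find that, for each
fixed $u\neq0$,
\begin{equation}\label{eq:k2}
d\big(x,c(u)\big)^2=u^2-2ku+O(\rho^2)\qquad\text{as }x\to m.
\end{equation}

Take small $h_1,h_2\ne0$ with $\alpha h_1\ge0$ and $\beta h_2\ge0$, and put
\[ \tilde\mu:=\mu+\frac{\alpha}{2h_1}\delta_{c(h_1)},\qquad
   \tilde\nu:=\nu+\frac{\beta}{2h_2}\delta_{c(h_2)} . \]
We claim that
\begin{equation}\label{eq:slope}
S_{\tilde\mu}(m)^2\le U_1-\frac{(f')^2}{4L^2},\qquad
S_{\tilde\nu}(m)^2\le U_2-\frac{(g')^2}{4L^2}.
\end{equation}
By symmetry, we treat only $\tilde\mu$. Let $\Phi:=F_{\mu+\lambda_1\delta_p}$ and
$r:=r_{\mu+\lambda_1\delta_p}(m)$. The derivative of $\Phi\circ c$ at $0$ is
$\dot\Phi=f'/L+2(1+\lambda_1)sL$. Using \eqref{eq:k2} with $u=h_1$ and with
$u=-sL$, we have
\[ F_{\tilde\mu}(x)-F_{\tilde\mu}(m)=\Phi(x)-\Phi(m)-\dot\Phi k+O(\rho^2). \]
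Fix $T\in\R$. By \eqref{eq:k1}, the point $c(k+T\rho)$ lies within
$\sqrt{1+T^2}\,\rho$ of $x$. Lemma \ref{lm:Lip} therefore gives
$|\dot\Phi|\le2r$ and
\[ \Phi(x)\ge\Phi(m)+\dot\Phi\,(k+T\rho)-2r\sqrt{1+T^2}\,\rho-o(\rho). \]
Hence $2S_{\tilde\mu}(m)\le\inf_T\{2r\sqrt{1+T^2}-\dot\Phi T\}
=\sqrt{4r^2-\dot\Phi^2}$. Since
\[ r^2=(1+\lambda_1)\{\theta_{\lambda_1}(\mu,p)+f+(1+\lambda_1)s^2L^2\}, \]
we have $r^2-\dot\Phi^2/4=U_1-(f')^2/(4L^2)$. This proves \eqref{eq:slope}.

As $h_1,h_2\to0$, we have
\[ \frac{[\delta_{c(h_1)},\nu]_m}{h_1}\to-\frac\beta2,\qquad
   \frac{[\mu,\delta_{c(h_2)}]_m}{h_2}\to-\frac\alpha2,\qquad
   [c(h_1),c(h_2)]_m=h_1h_2 . \]
Thus $[\tilde\mu,\tilde\nu]_m\to[\mu,\nu]_m-\alpha\beta/4$. Lemma \ref{lm:CS},
\eqref{eq:slope} and the Cauchy--Schwarz inequality now give
\begin{align*}
-2[\mu,\nu]_m
&\le tf'+sg'+2stL^2+\frac{f'g'}{2L^2}
 +2\sqrt{U_1-\frac{(f')^2}{4L^2}}\sqrt{U_2-\frac{(g')^2}{4L^2}}\\
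&\le tf'+sg'+2stL^2+2\sqrt{U_1U_2}.
\end{align*}
Finally, $I(\mu,\nu)=F_\mu(m)+F_\nu(m)-2[\mu,\nu]_m$ can be written as
$Z=f+g-2stL^2-2[\mu,\nu]_m$. This proves \eqref{eq:pt}.
\end{proof}

At a single value of $s$, the terms $f-sf'$ and $g-tg'$ may be large. They
disappear after integration in $s$ against a suitable weight.

\begin{proposition}\label{pr:key}
Let $(\mu,\nu,\gamma)$ be a random triple as above, taking finitely many values.
Put
\begin{gather*}
\Gamma:=\E[Z-f'(0)-g'(0)],\\
\Theta_1(\lambda):=\E[\theta_\lambda(\mu,p)],\qquad
\Theta_2(\lambda):=\E[\theta_\lambda(\nu,q)].
\end{gather*}
\begin{itemize}
\item[{\rm(i)}] If $\Theta_1(\lambda)\le U^2/(\lambda-1)$ for all $\lambda>1$, then
$\Gamma\le2U^2+2\Theta_2(0)$.
\item[{\rm(ii)}] If $\Theta_1(\lambda)\le U^2/\lambda$ for all $\lambda>0$, then
$\Gamma\le2U^2+4\Theta_2(1)$.
\item[{\rm(iii)}] In all cases, $\Gamma\le(e/2)\Theta_1(1)+2\Theta_2(0)$.
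\end{itemize}
\end{proposition}

\begin{proof}
We use the variable $v=s/t$, so that $s=v/(1+v)$ and $t=1/(1+v)$. The functions
$G(v):=\E[f(s)]/s$ and $H(v):=\E[g(t)]/t$ are locally Lipschitz on $(0,\infty)$.
By concavity, $G\le\E[f'(0)]$ and $H\le\E[g'(0)]$. Almost everywhere,
\begin{align*}
\E[f+tf']&=G+vG', & \E[f-sf']&=-v^2G',\\
\E[g+sg']&=H-vH', & \E[g-tg']&=H'.
\end{align*}
Let $0<v_0<v_1$, and let $W$ be a smooth function on $[v_0,v_1]$ with $W(v_0)=0$,
$W(v_1)=1$ and $W'>0$ in the interior. Put
\[ P:=\frac1v+\frac{1-W}{v^2W'},\qquad Q:=v+\frac{W}{W'} . \]
Choose continuous functions $\lambda_1,\lambda_2\ge0$ of $v\in(v_0,v_1)$ with
$(1+\lambda_1)(1+\lambda_2)\le PQ$. Taking expectations in Lemma \ref{lm:pt} and
multiplying by $W'$, we obtain
\[ \E[Z]\,W'\le-\{(1-W)G\}'+(WH)'
   +\{P\Theta_1(\lambda_1)+Q\Theta_2(\lambda_2)\}W'. \]
The first two terms on the right integrate to $G(v_0)+H(v_1)$. Hence
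\begin{equation}\label{eq:int}
\Gamma\le\int_{v_0}^{v_1}\{P\Theta_1(\lambda_1)+Q\Theta_2(\lambda_2)\}W'\,dv .
\end{equation}
Since $PW'=-\{(1-W)/v\}'$ and $QW'=(vW)'$, we also have
\begin{equation}\label{eq:PQ}
\int_{v_0}^{v_1}PW'\,dv=\frac1{v_0},\qquad \int_{v_0}^{v_1}QW'\,dv=v_1 .
\end{equation}

For (iii), take $W=1+\log(v/2)$ on $[2/e,2]$. Then $PQ=(2-W)(1+W)\ge2$, so we may
choose $\lambda_1=1$ and $\lambda_2=0$ in \eqref{eq:int}.

For (i) and (ii), take $v_0=e^{-3}v_1$ and $W=u^2$, where
$u:=1+\frac13\log(v/v_1)\in[0,1]$. Then
\[ P=\frac{3+2u-3u^2}{2uv},\qquad Q=\frac{(2+3u)v}{2},\qquad
   PQ-2=\frac{6+5u-9u^3}{4u}. \]
The concave function $6+5u-9u^3$ is at least $2$ on $[0,1]$, so $PQ>2$. Moreover,
\[ J:=v_1\int_{v_0}^{v_1}\frac{PW'}{PQ-2}\,dv
 =\int_0^1\Big\{1+\frac{u(9u^2-6u-1)}{6+5u-9u^3}\Big\}\,2ue^{3(1-u)}\,du . \]
The convex function $9u^2-6u-1$ is negative on $[0,4/5]$ and equals $2$ at $u=1$.
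Hence the fraction in the braces is at most $5(u-4/5)_+$. On $[4/5,1]$ we have
$2ue^{3(1-u)}\le\frac85e^{3/5}<3$. Therefore
\[ J\le\frac29(e^3-4)+3\int_{4/5}^1 5\Big(u-\frac45\Big)du<3.6+0.3<4 . \]
In case (i), choose $v_1=2$, $\lambda_1=PQ-1$ and $\lambda_2=0$. Then
\eqref{eq:int} and \eqref{eq:PQ} give $\Gamma\le JU^2/2+2\Theta_2(0)$. In case
(ii), choose $v_1=4$, $\lambda_1=PQ/2-1$ and $\lambda_2=1$, which gives
$\Gamma\le JU^2/2+4\Theta_2(1)$.
\end{proof}

\section{Markov type of Alexandrov spaces}\label{sc:thm}

Fix a chain satisfying \eqref{eq:A} and a configuration
$x=(x_1,\ldots,x_N)\in X^N$. For $y,z\in X^N$ and $l\ge0$, put
\[ B_l(y,z):=\sum_{i,j}\pi_ia_{ij}^{(l)}d(y_i,z_j)^2,\qquad
   D(y,z):=\sqrt{B_0(y,z)} . \]
Then $B_l$ is symmetric, $\cE(l)=B_l(x,x)$, and $D$ is a metric on $X^N$. We also
put
\[ \cV(z):=\min_{y\in X^N}B_1(y,z)
   =\sum_i\pi_iV\Big(\sum_ja_{ij}\delta_{z_j}\Big). \]

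We begin with even times. Iterated barycenters along a Markov chain were used by
Mendel and Naor \cite{MN} to prove metric Markov cotype under assumptions of
nonpositive curvature type. In our setting the variance inequality
\eqref{eq:Jen} has the opposite direction, and it yields Markov type.

\begin{lemma}\label{lm:even}
For all $z\in X^N$ and $k\ge0$, we have $B_{2k}(z,z)\le2k\cV(z)$.
\end{lemma}

\begin{proof}
Let $b_i$ be a barycenter of $\sum_ja_{ij}\delta_{z_j}$. By reversibility and
\eqref{eq:Jen}, for any $y\in X^N$ and $l\ge0$,
\[ B_{l+1}(z,y)=\sum_{i,n}\pi_ia^{(l)}_{in}\sum_ja_{ij}d(z_j,y_n)^2
   \le\cV(z)+B_l(b,y). \]
Using this at both ends, we get $B_{2k+2}(z,z)\le2\cV(z)+B_{2k}(b,b)$. As
$\cV(b)\le B_1(z,b)=\cV(z)$, the lemma follows by induction on $k$.
\end{proof}

For odd times, set
\[ \mu_i:=\sum_ja_{ij}\delta_{x_j},\qquad
   \phi(y):=B_1(y,x)=\sum_i\pi_iF_{\mu_i}(y_i). \]
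From now on, $z_i$ denotes a fixed barycenter of $\mu_i+\delta_{x_i}$. Thus $z$
minimizes $\phi+D(\cdot,x)^2$ on $X^N$. We introduce the nonnegative numbers
\begin{gather*}
R:=D(z,x),\qquad \kappa:=\phi(z)-\cV(z),\\
\eta:=\cE(1)-\phi(z)-R^2=\sum_i\pi_i\theta_1(\mu_i,x_i),\\
\Theta(\lambda):=\sum_i\pi_i\theta_\lambda(\mu_i,z_i)
=\phi(z)-\min_{y\in X^N}\{\phi(y)+\lambda D(y,z)^2\}.
\end{gather*}

\begin{lemma}\label{lm:odd}
For every odd $l\ge3$, we have
\begin{equation}\label{eq:odd}
\cE(l)\le l\{\cE(1)-\eta\}-(l-5)R^2 .
\end{equation}
In addition,
\begin{equation}\label{eq:odd3}
\cE(3)\le3\{\cE(1)-\eta\}-2\kappa+\frac e2\Theta(1).
\end{equation}
\end{lemma}

\begin{proof}
Choose geodesics $\gamma_{ij}$ from $z_i$ to $z_j$ such that $\gamma_{ji}$ is the
reverse of $\gamma_{ij}$, and geodesics $\xi_{ik}$ from $z_i$ to $x_k$. We apply
Proposition \ref{pr:key} to the triple $(\mu_i,\delta_{x_j},\gamma_{ij})$, where
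$(i,j)$ has the law $\pi_ia_{ij}^{(l-1)}$. For this choice,
\[ \E[Z]=\cE(l)-\phi(z)-R^2-B_{l-1}(z,z),\qquad
   \Theta_1=\Theta,\qquad \Theta_2(0)=R^2 . \]
By \eqref{eq:f'} and the symmetry of the law of $(i,j)$,
\[ \E[f'(0)+g'(0)]\le-2\sum_{i,j}\pi_ia_{ij}^{(l-1)}
 \Big\{\sum_ka_{ik}\langle\xi_{ik},\gamma_{ij}\rangle
 +\langle\xi_{ii},\gamma_{ij}\rangle\Big\}. \]
Each expression in braces vanishes by Lemma \ref{lm:bar}, because $z_i$ is a
barycenter of $\mu_i+\delta_{x_i}$. Lemma \ref{lm:even} gives
$B_{l-1}(z,z)\le(l-1)\{\phi(z)-\kappa\}$, and so
\begin{equation}\label{eq:Gam}
\Gamma\ge\E[Z]\ge\cE(l)-l\{\cE(1)-\eta\}+(l-1)(R^2+\kappa).
\end{equation}
The minimality of $z$ and the triangle inequality imply
\[ \phi(y)\ge\phi(z)+R^2-D(y,x)^2\ge\phi(z)-2RD(y,z)-D(y,z)^2 . \]
Hence $\Theta(\lambda)\le R^2/(\lambda-1)$ for $\lambda>1$, and Proposition
\ref{pr:key}(i) shows $\Gamma\le4R^2$. Together with \eqref{eq:Gam}, this gives
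\eqref{eq:odd}. For $l=3$, Proposition \ref{pr:key}(iii) and \eqref{eq:Gam} give
\eqref{eq:odd3}.
\end{proof}

The inequality \eqref{eq:odd} settles all odd $l\ge5$. For $l=3$ it leaves the
error $2R^2$. We shall cancel this error by a second estimate, in which $R^2$
appears with the opposite sign.

\begin{lemma}\label{lm:three}
We have $\cE(3)\le3\cE(1)-(3-e)\eta$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails. Put $\sigma:=\sqrt{2\eta}$. By (M), there is a
minimizer $w\in X^N$ of $\phi+2\sigma D(\cdot,z)$. Put
\[ \rho:=D(w,z),\qquad \Delta:=\phi(z)-\phi(w)-2\sigma\rho\ge0 . \]
For all $y\in X^N$, the minimality of $w$ gives
\begin{equation}\label{eq:env}
\phi(y)\ge\phi(z)-\Delta-2\sigma D(y,z),\qquad
\phi(y)\ge\phi(w)-2\sigma D(y,w).
\end{equation}
The first inequality implies $\Theta(1)\le\Delta+\sigma^2$. So \eqref{eq:odd3}
yields
\[ \cE(3)\le3\cE(1)-(3-e)\eta-2\kappa+\frac e2\Delta . \]
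By our assumption, it follows that
\begin{equation}\label{eq:Dk}
\Delta>\kappa\ge0 .
\end{equation}
In particular, $w\ne z$ and $\rho>0$.

Let $\lambda:=\sigma/\rho$. We have $2\sigma t\le\lambda t^2+\sigma\rho$ for all
$t$, with equality at $t=\rho$. Hence $w$ also minimizes
$\phi+\lambda D(\cdot,z)^2$, that is, each $w_i$ is a barycenter of
$\mu_i+\lambda\delta_{z_i}$. Choose geodesics $\gamma_{ij}$ from $w_i$ to $x_j$ and
$\zeta_i$ from $w_i$ to $z_i$. Lemma \ref{lm:bar} shows that
\begin{equation}\label{eq:bal}
\sum_ja_{ij}\langle\gamma_{ij},\zeta_i\rangle=-\lambda|\zeta_i|^2,\qquad
\sum_{j,k}a_{ij}a_{ik}\langle\gamma_{ik},\gamma_{ij}\rangle=\lambda^2|\zeta_i|^2 .
\end{equation}
Note also that $\sum_i\pi_i|\zeta_i|^2=\rho^2$.

We apply Proposition \ref{pr:key}(ii) to the triple $(\mu_i,\mu_j,\gamma_{ij})$,
where $(i,j)$ has the law $\pi_ia_{ij}$. Here
$\E[Z]=\cE(3)-2\phi(w)-\cE(1)$ and $\Theta_2(1)=\eta$. By the second inequality in
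\eqref{eq:env}, we may take $U=\sigma$. Thus
\begin{equation}\label{eq:second}
\cE(3)\le\cE(1)+2\phi(w)+\E[f'(0)]+\E[g'(0)]+2\sigma^2+4\eta .
\end{equation}
From \eqref{eq:f'} and \eqref{eq:bal} we get
\begin{equation}\label{eq:fb}
\E[f'(0)]\le-2\lambda^2\rho^2=-2\sigma^2 .
\end{equation}

To estimate $g'(0)$, consider the probability measures
\[ \omega_j^t:=\sum_ia_{ji}\delta_{\gamma_{ij}(1-t)},\qquad
   \omega_j:=\omega_j^{1/2}. \]
For $0<t\le1/2$, the monotonicity \eqref{eq:mono} and Lemma \ref{lm:Lip} give
\begin{gather*}
S_{\omega_j^t}(x_j)\le2tS_{\omega_j}(x_j)\le2t\,r_{\omega_j}(x_j),\\
S_{\mu_j}(x_j)^2=S_{\mu_j+\delta_{x_j}}(x_j)^2\le2\theta_1(\mu_j,x_j).
\end{gather*}
By reversibility, $\E[g(t)]=-2\sum_j\pi_j[\mu_j,\omega_j^t]_{x_j}$. Hence Lemma
\ref{lm:CS} and the Cauchy--Schwarz inequality imply
\begin{equation}\label{eq:gb}
\E[g'(0)]\le4\sigma\Big\{\sum_j\pi_jr_{\omega_j}(x_j)^2\Big\}^{1/2}.
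\end{equation}
Let $b_j$ be a barycenter of $\omega_j$, and let $m_{ij}:=\gamma_{ij}(1/2)$. By
\eqref{eq:hinge} and \eqref{eq:bal},
\[ \sum_{i,j}\pi_ia_{ij}d(z_i,m_{ij})^2\le\rho^2+\frac14\phi(w)+\sigma\rho . \]
Since $d(z_i,b_j)^2\le2d(z_i,m_{ij})^2+2d(m_{ij},b_j)^2$, we deduce
\[ \cV(z)\le B_1(z,b)
   \le2\rho^2+\frac12\phi(w)+2\sigma\rho+2\sum_j\pi_jV(\omega_j). \]
As $\sum_j\pi_jF_{\omega_j}(x_j)=\phi(w)/4$, this and \eqref{eq:Dk} give
\[ \sum_j\pi_jr_{\omega_j}(x_j)^2
   \le\rho^2+\frac12\{\phi(w)+2\sigma\rho-\cV(z)\}
   =\rho^2+\frac{\kappa-\Delta}{2}\le\rho^2 . \]
So \eqref{eq:gb} becomes $\E[g'(0)]\le4\sigma\rho$. Substituting this and
\eqref{eq:fb} into \eqref{eq:second}, we arrive at
\[ \cE(3)\le\cE(1)+2\{\phi(z)-\Delta\}+4\eta\le3\cE(1)+2\eta-2R^2 . \]
On the other hand, \eqref{eq:odd} says $\cE(3)\le3\cE(1)-3\eta+2R^2$. The average
of these two inequalities is $\cE(3)\le3\cE(1)-\eta/2$. As $3-e<1/2$, this
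contradicts our assumption.
\end{proof}

\begin{theorem}\label{th:main}
Every Alexandrov space $(X,d)$ of nonnegative curvature satisfies
$M_2(X)=M_2^*(X)=1$. That is, for every chain satisfying \eqref{eq:A}, all
$x_1,\ldots,x_N\in X$ and every $l\in\N$,
\[ \sum_{i,j=1}^N\pi_ia_{ij}^{(l)}d(x_i,x_j)^2
   \le l\sum_{i,j=1}^N\pi_ia_{ij}d(x_i,x_j)^2 . \]
\end{theorem}

\begin{proof}
We may assume that $X$ has more than one point and, after passing to the
ultrapower, that it satisfies (M). The case $l=1$ is trivial. For even $l$, Lemma
\ref{lm:even} gives
\begin{equation}\label{eq:even}
\cE(l)\le l\cV(x)\le l\phi(z)\le l\{\cE(1)-\eta\}.
\end{equation}
For odd $l\ge5$ we use \eqref{eq:odd}, and for $l=3$ we use Lemma \ref{lm:three}.
Since $\eta\ge0$, the theorem follows.
\end{proof}

The factor $l$ cannot be lowered for any $l$ as soon as $X$ has two points. Indeed,
for the chain on two points which jumps with probability $\ve$, the ratio
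$\cE(l)/\cE(1)$ tends to $l$ as $\ve\downarrow0$.

\begin{corollary}\label{cr:char}
For a geodesic metric space $X$, the following are equivalent.
\begin{itemize}
\item[{\rm(i)}] $X$ is an Alexandrov space of nonnegative curvature.
\item[{\rm(ii)}] $M_2^*(X)=1$.
\item[{\rm(iii)}] $M_2(X)=1$.
\end{itemize}
\end{corollary}

\begin{proof}
Theorem \ref{th:main} shows that (i) implies (ii), and (ii) clearly implies (iii).
The converse direction goes back to Ohta and Pichot \cite{OP}; we give a proof for
completeness. If (iii) holds, then the terms of order $\alpha^2$ in \eqref{eq:M}
give $\cE(2)\le2\cE(1)$. Take a probability measure
$\mu=\sum_{i=1}^na_i\delta_{x_i}$ with all $a_i>0$, and a point $x_0$. Consider the
chain on $\{0,\ldots,n\}$ with $a_{0i}=a_i$, $a_{i0}=\ve$ and $a_{ii}=1-\ve$ for
$i\ge1$. It is reversible for $\pi_i=\pi_0a_i/\ve$, and
\[ \cE(1)=2\pi_0F_\mu(x_0),\qquad
   \cE(2)=\pi_0\{I(\mu,\mu)+2(1-\ve)F_\mu(x_0)\}. \]
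Letting $\ve\downarrow0$ gives $[\mu,\mu]_{x_0}\ge0$, and Theorem \ref{th:S} yields
(i).
\end{proof}

Theorems \ref{th:Ball} and \ref{th:main} remove the factor $1+\sqrt2$ from the
extension theorem in \cite{O1}.

\begin{corollary}\label{cr:Lip}
Each Lipschitz map $h$ from a subset of an Alexandrov space $X$ of nonnegative
curvature to a $2$-uniformly convex Banach space $Y$ has an extension
$\tilde h:X\to Y$ with $\Lip(\tilde h)\le6C_2(Y)\Lip(h)$.
\end{corollary}

\section{Additional remarks}\label{sc:rem}

The proof also gives information on the case of equality. By \eqref{eq:even},
\eqref{eq:odd} and Lemma \ref{lm:three}, if $\cE(l)=l\cE(1)$ for a single $l\ge2$,
then $\eta=0$. Each $x_i$ is then a barycenter of $\mu_i+\delta_{x_i}$. By Lemma
\ref{lm:bar}, we get $\sum_ja_{ij}\langle\xi_{ij},\zeta\rangle=0$ for any geodesics
$\xi_{ij}$ from $x_i$ to $x_j$ and any geodesic $\zeta$ issuing from $x_i$. In this
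sense, equality can hold only if the map $i\mapsto x_i$ is harmonic.

For the spaces treated in \cite{Z1} and \cite{Z2}, the constant $1$ is obtained by
reduction to a Hilbert space. A natural way to attempt such a reduction in general
is the tree comparison of Lebedeva, Petrunin and Zolotov \cite{LPZ}, which lifts a
tree of points to a Hilbert space, preserving the lengths of its edges and not
decreasing the other distances. However, they proved that for a Riemannian
manifold the comparison for a single tree with seven vertices already implies the
Ma--Trudinger--Wang condition, which is more restrictive than nonnegative
curvature. The setting of Section \ref{sc:comp}, two families of points attached to
the ends of a geodesic, is that of their bipolar comparison. Proposition
\ref{pr:key} may be regarded as an averaged substitute for it which needs only
nonnegative curvature, at the price of the error terms $\Theta_1$ and $\Theta_2$.

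\end{document}
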